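\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}
\newenvironment{restate}[2]{\trivlist\item[\hskip\labelsep\bfseries #1~\ref{#2}.]\itshape}{\endtrivlist}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\hD}{\widehat D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
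\newcommand{\ftr}{\operatorname{tr}^\flat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A Hodge index theorem]{A Hodge index theorem for the dual symplectic category and applications to Geometric Quantization and zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The morphisms of Weitsman's cohomology category are closed forms with values in a prequantum line bundle. We show that on a surface their natural pairing has finitely many positive squares, and that the number of these is the dimension of the quantization. This allows quantization to be defined without a polarization. It also gives an exact theorem on invariance of polarization: at every level, for every real polarization with Morse singularities and every complex structure, harmonic projection is an isomorphism between the two quantizations. In each higher dimension we give counterexamples at every level. We then apply these ideas to periodic orbits, assuming that they are nondegenerate but assuming no hyperbolicity. Every prequantized area preserving map has a finite dimensional quantization whose traces give the sums over periodic points up to a polynomial error. For every nondegenerate Reeb flow on a closed three-manifold, the dynamical zeta function extends holomorphically to the half plane $\Re s>0$, and its zeros there are the values of $s$ for which a twisted closed current exists.
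\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{We} J.~Weitsman studies prequantum systems $(M^{2m},\omega,\cL,\nabla)$, where $(M,\omega)$ is a closed connected symplectic manifold and $\nabla$ is a unitary connection on a hermitian line bundle $\cL$ with $\nabla^2=-i\omega\wedge$. From the spaces
\[
D^m(M,\cL)=\{x\in\Omega^m(M,\cL):\nabla x=0\}
\]
he builds a category dual to Weinstein's symplectic ``category''. Both standard kinds of quantization are visible in these spaces. A Bohr--Sommerfeld Lagrangian, that is, one carrying a nonzero parallel section of $\cL$, defines a closed current once it is oriented. A compatible complex structure $J$ defines the finite dimensional subspace
\[
Q_J=H^0(M,\cL\otimes K_M)\subset D^m(M,\cL).
\]
For sufficiently positive $\cL$ this is Weitsman's space of harmonic forms $Q(M)=\ker\nabla\cap\ker\nabla^*$.\footnote{On a surface of genus $g$ the two agree when $\deg\cL>2g-2$, and so always on the sphere and the torus. Our results on $Q_J$ hold in every positive degree.} We write $P_J$ for the $L^2$ projection onto $Q_J$, which is also defined on currents.

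Two of the questions that close \cite{We} concern the basic problem of geometric quantization, its independence of the polarization. Can the quantization be defined without choosing $J$? Does $P_J$ take the Bohr--Sommerfeld leaves of a real polarization to a basis?

In this paper we answer both questions for surfaces, and show that the second has a negative answer in all higher dimensions. The structure that we find on $D^1$ is invariant under all symmetries of the prequantum system, and so it can be applied to dynamics. This leads to a trace formula for area preserving maps, and to the analytic continuation of the zeta functions of Reeb flows in dimension three, in both cases without hyperbolicity.

\subsection{The Hodge index theorem}

Let $M$ be a surface of genus $g$, and put
\[
\kappa=\deg\cL+g-1 ,
\]
which is $\dim Q_J$ by Riemann--Roch. As in \cite{We}, $c(x,y)$ denotes the wedge product contracted by the hermitian metric $\langle\cdot,\cdot\rangle$, antilinear in $x$. Composition of morphisms in the dual category gives the hermitian form
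\[
[x,y]=-i\int_M c(x,y),\qquad x,y\in\Omega^1(M,\cL).
\]
Let $\hD$ be the space of $\nabla$-closed $\cL$-valued one-forms in the Sobolev space $L^2_{-1}$. Neither $\hD$ nor $[\cdot,\cdot]$ involves a polarization.

A subspace $W$ is \emph{nonnegative} if $[x,x]\ge0$ on $W$. A \emph{Pontryagin space with $\kappa$ positive squares} is the orthogonal sum of a positive definite space of dimension $\kappa$ and a Hilbert space with the sign of its inner product reversed.

\begin{restate}{Theorem}{index}
The form $[\cdot,\cdot]$ extends continuously from the dense subspace $D^1(M,\cL)$ to $\hD$, and makes $\hD$ a Pontryagin space with $\kappa$ positive squares. For every $J$, the space $Q_J$ is a maximal nonnegative subspace, and $P_J$ maps every maximal nonnegative subspace isomorphically onto $Q_J$.
\end{restate}

We therefore define a \emph{quantization} of $M$ to be a maximal nonnegative subspace of $\hD$. As van Hove's theorem leads one to expect, no one of these subspaces is singled out. But the class is intrinsic, and we will see that complex polarizations, real polarizations and dynamical systems all provide members of it. The case $\kappa=1$ has the following consequence.

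\begin{restate}{Corollary}{hyp}
The group $\operatorname{Ham}(S^2)$ acts faithfully by isometries on infinite dimensional complex hyperbolic space, with no fixed point in the space or in its boundary. The embedded circles that bisect the area inject equivariantly into the boundary.
\end{restate}

Theorem \ref{index} is a curved version of Riemann's bilinear relations. For flat bundles on a punctured sphere, the corresponding finite dimensional signature computation is due to Deligne--Mostow and Thurston \cite{DM,Th}. The space $D^1$ is also a Fourier component of the closed forms in Rumin's complex \cite{R} on the circle bundle, and our decomposition of it is close to the spectral computation of Biquard--Herzlich--Rumin \cite{BHR}.

\subsection{Application to invariance of polarization}

By a real polarization of a surface we mean a Morse function $\pi\colon M\to B$, where $B$ is $\R$ or $S^1$. Its leaves are the connected components of the fibres. In Section \ref{pol} we define a subspace $Q_\pi\subset\hD$ as a direct sum over the leaves. A smooth circle contributes its current if it is Bohr--Sommerfeld, and nothing otherwise. A leaf through saddle points contributes the nonnegative part of an explicit hermitian form on its twisted cycles.

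\begin{restate}{Theorem}{invariance}
For every real polarization $\pi$ of a surface and every compatible complex structure $J$, the map $P_J\colon Q_\pi\to Q_J$ is an isomorphism. In particular the projections of the Bohr--Sommerfeld circles are linearly independent, and they form a basis if $\pi$ has no saddle points.
\end{restate}

Here $\pi$ and $J$ are unrelated, and no limit is taken. Projections of Bohr--Sommerfeld leaves were studied at large level by Borthwick--Paul--Uribe \cite{BPU}, and proposed as bases by Tyurin \cite{Ty}. Other results on invariance of polarization compare dimensions \cite{An,HKY}, or use complex structures adapted to the real polarization or degenerating to it \cite{BFMN,Y}. At saddle points the approach by sheaf cohomology gives infinite dimensional contributions \cite{HM}.

The restriction to surfaces is necessary, even for polarizations without singularities.

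\begin{restate}{Theorem}{counter}
Let $m\ge2$ and $k\ge1$. There is a flat abelian variety of complex dimension $m$, with $\cL$ the $k$-th power of a principal polarization, and a smooth Lagrangian torus fibration on it, whose Bohr--Sommerfeld leaves have linearly dependent projections to $Q(M)$. These projections do not span $Q(M)$.
\end{restate}

\subsection{Application to periodic orbits}

Let $\phi$ be a quantomorphism of a surface: a smooth area preserving diffeomorphism together with a unitary lift to $\cL$ that preserves $\nabla$. Every Hamiltonian diffeomorphism has such a lift. Write $T$ for pullback by $\phi$ on $\cL$-valued forms. At a fixed point $x$ of $\phi^n$, the operator $T^n$ multiplies the value of a section by a phase $e^{iA_n(x)}$, where $A_n(x)$ is the symplectic action. If the fixed points of $\phi^n$ are nondegenerate, put
\[
N_n=\sum_{\phi^n(x)=x}\operatorname{sign}\det(1-d_x\phi^n)\,e^{iA_n(x)} .
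\]
This is the Blattner--Kostant--Sternberg pairing, in the sense of \cite{We}, of the graph of $\phi^n$ with the diagonal. There is in general no exponential bound on the number of terms.

\begin{restate}{Theorem}{trace}
Every quantomorphism $\phi$ of a surface has a $T$-invariant quantization $Q_\phi\subset\hD$ such that
\[
N_n=-\tr\bigl(T^n|_{Q_\phi}\bigr)+O(n^{2\kappa+3})
\]
over all $n\geq 1$ for which $\phi^n$ has nondegenerate fixed points. If this holds for every $n$, then $\exp\sum_{n\ge1}N_nz^n/n$ extends holomorphically to the unit disc, where it has at most $\kappa$ zeros.
\end{restate}

For Anosov maps at large level, Faure and Tsujii \cite{FT} construct from the dynamics a quantization of Riemann--Roch dimension that satisfies a trace formula. Their result holds in all dimensions and has a much smaller error. Theorem \ref{trace} shows that on surfaces the phenomenon needs neither hyperbolicity nor a semiclassical limit.

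Our last theorem is the counterpart for flows. Let $\alpha$ be a smooth contact form on a closed three-manifold $Y$, all of whose closed Reeb orbits are nondegenerate. For a closed orbit $\gamma$, possibly multiply covered, let $T_\gamma$ be its period, $m(\gamma)$ its multiplicity and $P_\gamma$ its linearized return map. Put $\epsilon(\gamma)=\operatorname{sign}\det(1-P_\gamma)$ and
\begin{equation}\label{zeta}
\zeta(s)=\exp\sum_\gamma\frac{\epsilon(\gamma)}{m(\gamma)}e^{-sT_\gamma}.
\end{equation}
Formally this is the product over simple orbits of $(1-e^{-sT_\gamma})^{-1}$, $1-e^{-sT_\gamma}$ or $1+e^{-sT_\gamma}$, according as $\gamma$ is elliptic, positive hyperbolic or negative hyperbolic. It is the generating series for the Euler characteristic of filtered embedded contact homology; see Hutchings \cite{Hu}, where it is treated as a formal series. We sum \eqref{zeta} by inserting $\chi(T_\gamma/T)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, and letting $T\to\infty$.

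\begin{restate}{Theorem}{reeb}
Let $\alpha$ be a nondegenerate contact form on a closed three-manifold. The series \eqref{zeta}, summed as above, converges for large $\Re s$, and $\zeta$ extends holomorphically to $\Re s>0$. It vanishes at such a point $s$ if and only if
\[
du+s\,\alpha\wedge u=0
\]
for some nonzero one-form $u$ of class $L^2_{-1}$.
\end{restate}

Thus the zeros occur where the analogue of $\hD$ for the connection $d+s\alpha$ is nonzero. The theorem applies, for example, to the geodesic flow of any bumpy metric on any closed surface. The half plane is optimal, since an irrational ellipsoid has $\zeta(s)=(1-e^{-as})^{-1}(1-e^{-bs})^{-1}$.

Meromorphic continuation is known for Anosov flows \cite{GLP,DZ}, Axiom~A flows \cite{DG} and pseudo-Anosov flows \cite{JZ}. We know of no earlier result for general Reeb flows. The nearest analogue is the kneading theory of Milnor and Thurston \cite{MT} for interval maps. The idea of conjugating transfer operators by a homotopy for the de Rham complex comes from the higher dimensional kneading theory of Kitaev, Baillif and Baladi \cite{BB}, where the domain of continuation depends on the expansion of the map.

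Section \ref{hodge} proves the index theorem. Section \ref{pol} treats real polarizations and gives the counterexamples. The trace formula is proved in Section \ref{maps}. Section \ref{flows}, which uses only Section \ref{flat} from what precedes it, treats Reeb flows and ends with some questions.

\section{The index of the pairing}\label{hodge}

Let $M$ be a surface. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for $L^2$ products and norms. Define $b\colon\Omega^1(M,\cL)\to\Omega^0(M,\cL)$ by $\nabla y=-i(by)\,\omega$, so that $D^1=\ker b$. Stokes' theorem and the curvature condition give\footnote{In the notation of \cite{We}, $b=-i\nabla^\Lambda$, and $b\nabla=1$ is the $\mathfrak{osp}(1|2)$ relation $\{\nabla,\nabla^\Lambda\}=iH$ in degree zero.}
\begin{equation}\label{stokes}
[\nabla f,y]=(f,by),\qquad b\nabla f=f .
\end{equation}
Hence $p=1-\nabla b$ is the projection onto $D^1$ along $\nabla\Omega^0$. These two subspaces are orthogonal for $[\cdot,\cdot]$, and therefore
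\begin{equation}\label{py}
[py,py]=[y,y]-\|by\|^2 .
\end{equation}

Now choose $J$, and write $\nabla=\nabla'+\nabla''$. For any one-form,
\[
[y,y]=\|y^{1,0}\|^2-\|y^{0,1}\|^2 .
\]
By \eqref{stokes}, $\|\nabla'f\|^2=\|\nabla''f\|^2+\|f\|^2$, so the elliptic operator $\nabla'$ is injective. Also $b=\nabla'^*$ on $(1,0)$-forms and $b=-\nabla''^*$ on $(0,1)$-forms. In particular $Q_J=\ker\nabla'^*$. By elliptic theory there is a unique pseudodifferential operator $F$ of order $-1$ such that, for all distributional one-forms $x$,
\begin{equation}\label{F}
x^{1,0}=P_Jx+\nabla'Fx .
\end{equation}
It satisfies $F\nabla=1$, and it vanishes on $Q_J$ and on $(0,1)$-forms.

\begin{proposition}\label{decomp}
The map $(q,y)\mapsto x=q+py$ is a topological isomorphism
\[
Q_J\oplus L^2_1(\Lambda^{0,1}\otimes\cL)\longrightarrow\hD ,
\]
and $q=P_Jx$. It takes the smooth pairs onto $D^1$, and for these
\begin{equation}\label{sig}
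[x,x]=\|q\|^2-\|y\|^2-\|by\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The map is continuous because $p$ has order two. If $x=q+y-\nabla by$, then $P_Jx=q$ and $Fx=-by$, so $y=x-P_Jx-\nabla Fx$. This proves injectivity.

Conversely, given $x\in\hD$, put $q=P_Jx$ and $y=x-q-\nabla Fx$. Then $y$ has type $(0,1)$ by \eqref{F}, and $by=-Fx\in L^2$. Since $b$ is elliptic on $(0,1)$-forms, $y\in L^2_1$, and $y$ is smooth if $x$ is. We have $x=q+py$. Finally $[q,py]=[q,y]=0$, so \eqref{sig} follows from \eqref{py}.
\end{proof}

\begin{theorem}\label{index}
The form $[\cdot,\cdot]$ extends continuously from the dense subspace $D^1(M,\cL)$ to $\hD$, and makes $\hD$ a Pontryagin space with $\kappa$ positive squares. For every $J$, the space $Q_J$ is a maximal nonnegative subspace, and $P_J$ maps every maximal nonnegative subspace isomorphically onto $Q_J$.
\end{theorem}

\begin{proof}
By the elliptic estimate, $\|y\|^2+\|by\|^2$ is equivalent to the square of the $L^2_1$ norm on $(0,1)$-forms. So the first assertion follows from Proposition \ref{decomp}. The proposition also shows that $P_J$ is the projection onto $Q_J$ orthogonal for $[\cdot,\cdot]$, and that its kernel in $\hD$ is negative definite.

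Hence $P_J$ is injective on every nonnegative subspace $W$. In particular $\dim W\le\kappa$, and $Q_J$ is maximal. If $P_JW\ne Q_J$, some nonzero $q\in Q_J$ is orthogonal to $W$, and then $W\oplus\C q$ is a larger nonnegative subspace.
\end{proof}

By continuity, the pairing of an element of $\hD$ with a smooth closed form is given by the original integral. Also \eqref{py} remains true whenever $y\in L^2$ and $by\in L^2$, since smooth forms are dense in the graph norm of $b$ by Friedrichs' lemma.

\section{Invariance of polarization}\label{pol}

\subsection{Currents carried by curves}

Let $G\subset M$ be a finite union of immersed circles whose only singularities are transverse double points. We regard $G$ as a graph with these points as vertices, and count an isolated embedded circle as one edge.

A \emph{cycle} on $G$ consists of a parallel section $s_e$ of $\cL$ along each oriented edge $e$, changing sign with the orientation, and satisfying $s_1+s_2+s_3+s_4=0$ at each vertex $v$. Here $s_j\in\cL_v$ are the values at $v$ on the four outgoing edges, numbered counterclockwise. A cycle defines a current $\xi$ by
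\[
\int_Mc(\xi,\eta)=\sum_e\int_ec(s_e,\eta).
\]
The vertex condition says that $\xi$ is closed, and $\xi\in L^2_{-1}$ by the Sobolev trace theorem. So the cycles form a finite dimensional subspace $\cZ(G)\subset\hD$.

\begin{lemma}\label{area}
For $\xi\in\cZ(G)$ we have $[\xi,\xi]=\sum_v\sum_{j<k}\Im\langle s_j,s_k\rangle$. In particular, cycles on different components of $G$ are orthogonal, and an embedded Bohr--Sommerfeld circle gives a null vector.
\end{lemma}

The contribution of $v$ is twice the signed area of the quadrilateral in $\cL_v$ with sides $s_j$; compare the area forms of \cite{Th}.

\begin{proof}
There is a section $f$ on $M\setminus G$, smooth up to $G$ from each side, whose boundary values to the right and left of each edge satisfy $f_r-f_l=s_e$. Indeed, near a point of $G$ choose a frame that is parallel along $G$. The vertex condition allows us to take $f$ constant on each sector in that frame. Then patch by a partition of unity.

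The singular part of the distribution $\nabla f$ is $\xi$, so $y=\xi-\nabla f$ is bounded. We have $by=-f$ and $\xi=py$. By \eqref{py} and Stokes' theorem,
\[
[\xi,\xi]=[y,y]-\|f\|^2=-i\int_{M\setminus G}d\,c(f,\nabla f)
=i\sum_e\int_ec(s_e,\nabla f_l)=i\sum_e\langle s_e,f_l\rangle\big|_{\partial e}.
\]
Here we used that $\nabla f_l=\nabla f_r$ along $e$. Take real parts, noting that $\Im\langle s_e,f_l\rangle=\Im\langle s_e,f_r\rangle$. A vertex then contributes $\sum_j\Im\langle s_j,f_j\rangle$, where $f_j=f_0-(s_1+\dots+s_j)$ is the value of $f$ in the sector following the $j$-th edge. Since $\sum s_j=0$, this is the stated expression.
\end{proof}

\begin{corollary}\label{hyp}
The group $\operatorname{Ham}(S^2)$ acts faithfully by isometries on infinite dimensional complex hyperbolic space, with no fixed point in the space or in its boundary. The embedded circles that bisect the area inject equivariantly into the boundary.
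\end{corollary}

\begin{proof}
Take $\deg\cL=2$, so that $\kappa=1$. The positive lines in $\hD$ form complex hyperbolic space, and the null lines form its boundary. A Hamiltonian diffeomorphism lifts to $\cL$ uniquely up to a phase, and the lift preserves $\hD$ and its form. A bisecting circle is Bohr--Sommerfeld, so it gives a null line, from which it is recovered as the support. A diffeomorphism preserving every bisecting circle is the identity, so the action is faithful.

Let $J$ be the round structure. A line invariant under $SU(2)$ is spanned by an invariant section of $(\Lambda^{1,0}\otimes\cL)\oplus(\Lambda^{0,1}\otimes\cL)$. The second summand has degree $4$, and so has no nonzero invariant section. Thus the line is $Q_J$. But $Q_J$ determines $J$, which is not preserved by $\operatorname{Ham}(S^2)$.
\end{proof}

\subsection{Real polarizations of surfaces}

Let $\pi\colon M\to B$ be a real polarization. Each leaf $C$ that is not a point is a graph of the kind just considered.

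\begin{definition}
Diagonalize the form of Lemma \ref{area} on $\cZ(C)$ with respect to the inner product $\sum_e|s_e|^2$. Let $Q(C)$ be the sum of the eigenspaces with nonnegative eigenvalue, and put $Q_\pi=\bigoplus_CQ(C)$.
\end{definition}

By Lemma \ref{area}, $Q_\pi$ is nonnegative, so it has dimension at most $\kappa$. In particular only finitely many leaves are Bohr--Sommerfeld circles. Let $G$ be the union of these and of the leaves through saddle points.

\begin{lemma}\label{perp}
If $x\in\hD$ is orthogonal to $\cZ(G)$, then $[x,x]\le0$.
\end{lemma}

\begin{proof}
The subspace $\cZ(G)^\perp$ is closed and of finite codimension, so its smooth elements are dense in it. Assume then that $x$ is smooth.

The periods of $x$ over all cycles on $G$ vanish. By the duality between twisted homology and cohomology of a graph, there is a continuous section $f$ over $G$ with $\nabla f=x$ along each edge. At a saddle, $f$ is smooth along each of the two branches, so it extends to a smooth section over $M$. We may also arrange that $\nabla f=x$ at each local extremum of $\pi$. Let $G'$ be the union of $G$ and the extrema, and put $y=x-\nabla f$, so that $x=py$.

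Near a leaf $C\subset G'$ on which $\pi=a$ we have
\begin{equation}\label{vanish}
|d\pi\wedge y|\le\text{const}\cdot|\pi-a| .
\end{equation}
At an extremum this holds because both factors vanish there. If $C\subset G$, then $d\pi\wedge y$ vanishes on $C$, and so it is divisible by $\pi-a$, which is locally a coordinate or a product of two coordinates.

Let $\beta\colon\R\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. Put $y_\varepsilon=\beta((\pi-a)/\varepsilon)\,y$ near each such leaf, and $y_\varepsilon=y$ elsewhere. By \eqref{vanish} and dominated convergence, $y_\varepsilon\to y$ and $by_\varepsilon\to by$ in $L^2$. So $[py_\varepsilon,py_\varepsilon]\to[x,x]$ by \eqref{py}.

Every leaf outside $G'$ is a circle with nontrivial holonomy. On it the equation $\nabla u=y_\varepsilon$ has a unique solution. These solutions form a smooth section $u$ vanishing near $G'$. The form $z=y_\varepsilon-\nabla u$ is a multiple of the real form $d\pi$, so $[z,z]=0$. Since $pz=py_\varepsilon$, formula \eqref{py} gives $[py_\varepsilon,py_\varepsilon]=-\|bz\|^2\le0$.
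\end{proof}

\begin{theorem}\label{invariance}
For every real polarization $\pi$ of a surface and every compatible complex structure $J$, the map $P_J\colon Q_\pi\to Q_J$ is an isomorphism. In particular the projections of the Bohr--Sommerfeld circles are linearly independent, and they form a basis if $\pi$ has no saddle points.
\end{theorem}

\begin{proof}
The map is injective because $Q_\pi$ is nonnegative. If it is not surjective, some nonzero $q\in Q_J$ is orthogonal to $Q_\pi$. We have an orthogonal sum $\cZ(G)=Q_\pi\oplus\cZ_-$ with $\cZ_-$ negative definite. Let $q_-$ be the orthogonal projection of $q$ to $\cZ_-$. Then $x=q-q_-$ is orthogonal to $\cZ(G)$, and
\[
[x,x]=[q,q]-[q_-,q_-]>0 .
\]
This contradicts Lemma \ref{perp}.
\end{proof}

\begin{remark}
The singular leaves cannot be omitted. Take $\deg\cL=2$ on the sphere, and a Morse function with one saddle, whose singular leaf divides the area into three equal parts. No smooth circle among the leaves is Bohr--Sommerfeld, while $\kappa=1$. The single state is carried by the figure eight.
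\end{remark}

\subsection{Higher dimensions}

For a Morse function $S$ on $\R^m/\Z^m$, write
\[
\Phi(S)=\sum_{dS(q)=0}(-1)^{\operatorname{ind}q}e^{-iS(q)},\qquad
\mu_j(S)=\sum_{dS(q)=0}(-1)^{\operatorname{ind}q}S(q)^j .
\]

\begin{lemma}\label{wind}
If $m\ge2$, there is a smooth family of Morse functions $S_u$ with $|dS_u|<\pi$, parametrized by a closed two-disc, such that $\Phi(S_u)$ is nonzero on the boundary circle and has winding number $\pm1$ there.
\end{lemma}

\begin{proof}
Start with any Morse function and an interval $[v_0,v_1]$ of regular values in its range. Since $m\ge2$, there are arbitrarily many disjoint boxes $B^{m-1}\times[v_0,v_1]$ on which the function is the last coordinate. Inside each we can create a cancelling pair of critical points, of indices $0,1$ or of indices $1,2$. Conjugating by a diffeomorphism of $[v_0,v_1]$, we can give the pair any critical values $v<v'$ in the open interval.

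This changes $(\mu_1,\mu_2)$ by $\pm(v'-v,\,v'^2-v^2)$, and both signs are available. These vectors form a nonempty symmetric open set, so their finite sums fill $\R^2$. Thus there is a Morse function $S$ with $\mu_1(S)=\mu_2(S)=0$.

Now add small multiples $u_1,u_2$ of bump functions equal to $1$ near a maximum point and a minimum point of $S$. The resulting map $u\mapsto(\mu_1,\mu_2)$ has Jacobian $\pm2(\max S-\min S)\neq0$ at $u=0$. So it has winding number $\pm1$ on a small circle. Since $\mu_0$ is the Euler characteristic, which is zero, the members $S'$ of this family satisfy
\[
\Im\Phi(\varepsilon S')=-\varepsilon\mu_1(S')+O(\varepsilon^3),\qquad
\Re\Phi(\varepsilon S')=-\tfrac12\varepsilon^2\mu_2(S')+O(\varepsilon^4).
\]
Multiplying the family by a small $\varepsilon$ proves the lemma.
\end{proof}

\begin{theorem}\label{counter}
Let $m\ge2$ and $k\ge1$. There is a flat abelian variety of complex dimension $m$, with $\cL$ the $k$-th power of a principal polarization, and a smooth Lagrangian torus fibration on it, whose Bohr--Sommerfeld leaves have linearly dependent projections to $Q(M)$. These projections do not span $Q(M)$.
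\end{theorem}

\begin{proof}
Let $M$ have coordinates $q\in\R^m/\Z^m$ and $p\in\R^m/2\pi k\Z^m$, with $\omega=\sum dp_j\wedge dq_j$. Sections of $\cL$ are functions with $\psi(q,p+2\pi kn)=e^{2\pi ikn\cdot q}\psi(q,p)$ for $n\in\Z^m$, and $\nabla=d-ip\cdot dq$. For $t>0$ use the complex coordinates $z=tp+iq$. The cotangent bundle is trivial, so $Q(M)=Q_J$ by \cite[Section 5.1]{We} and Kodaira vanishing. A basis consists of the forms $\theta_b\,dz_1\wedge\dots\wedge dz_m$, where
\[
\theta_b=\sum_{n\equiv b\bmod k}e^{2\pi in\cdot q-t|p-2\pi n|^2/2},\qquad b\in(\Z/k)^m .
\]

Consider the Lagrangian fibration $(q,p)\mapsto p-dS_u(q)$. Its Bohr--Sommerfeld leaves are the tori $p=2\pi a+dS_u(q)$, $a\in(\Z/k)^m$, with parallel sections $e^{2\pi ia\cdot q+iS_u}$. Their currents pair with the basis by the square matrix
\[
\mathcal M_{ab}(u,t)=\sum_{n\equiv b-a}\int e^{2\pi in\cdot q-iS_u}\,e^{-t|dS_u-2\pi n|^2/2}\det(tS_u''+i)\,dq .
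\]
As $t\to\infty$ the terms with $n\ne0$ are exponentially small. By Laplace's method, $(2\pi t)^{-m/2}\mathcal M(u,t)$ converges to $\Phi(S_u)$ times the identity, uniformly in $u$. So for large $t$ the function $\det\mathcal M(u,t)$ has winding number $\pm k^m$ on the boundary circle, and it vanishes for some $u$ in the disc.
\end{proof}

\section{The trace formula for area preserving maps}\label{maps}

\subsection{Flat traces}\label{flat}

We recall some standard facts; see \cite{AB,G,DZ}. Let $\Psi^j$ denote the pseudodifferential operators of order $j$ on a closed manifold, with the topology of $S^j_{1,0}$ symbols.

Let $T$ be a pullback operator covering a diffeomorphism with nondegenerate fixed points, and let $A\in\Psi^j$. The kernel of $AT$ is conormal to the graph of the diffeomorphism, which is transverse to the diagonal. So it can be restricted to the diagonal and integrated, giving the flat trace $\ftr(AT)$.

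Likewise, let $T_t$ cover a nonsingular flow with nondegenerate closed orbits. The graph of the flow over $t>0$ is transverse to the product of $(0,\infty)$ and the diagonal. So $\ftr\int\chi(t)A(t)T_t\,dt$ is defined for smooth families $A(t)$ in $\Psi^j$ and $\chi\in C^\infty_c(0,\infty)$.

In both cases the flat trace is continuous in $A$, and is the ordinary trace when $A$ is smoothing. The heat operators $e^{-\varepsilon\Delta}$ are smoothing, have kernels uniformly bounded in $L^1$, and tend to the identity both in $\Psi^1$ and strongly on $L^2$. Inserting them gives the following properties.
\begin{enumerate}
\item[(F1)] The flat trace is unchanged by cyclic permutation of factors that are pseudodifferential operators or pullbacks, or smooth families of these.
\item[(F2)] If the operator is of trace class on $L^2$, its flat trace is its trace.
\item[(F3)] If the operator has a bounded kernel, its flat trace is at most a fixed constant times the supremum of the kernel.
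\end{enumerate}

\subsection{The quantization attached to a map}

Let $\phi$ be a quantomorphism of the surface $M$. Pullback commutes with $\nabla$, $b$ and $p$. We write $U$ for its action on sections, which is unitary on $L^2$, and $T$ for its action on one-forms. Then $T$ is an automorphism of the Pontryagin space $\hD$.

We use the invariant subspace theorem of Pontryagin, Iohvidov and Krein \cite{IKL}: \emph{an automorphism of a Pontryagin space with $\kappa$ positive squares has an invariant nonnegative subspace of dimension $\kappa$ on which all its eigenvalues have modulus at least one.} Let $Q_\phi$ be such a subspace. It need not be unique.

\begin{lemma}\label{growth}
The spectrum of $T$ on $\hD$ outside the closed unit disc is finite, and its spectral projection $\Pi_+$ has rank at most $\kappa$. Moreover
\[
\tr(T^n\Pi_+)=\tr\bigl(T^n|_{Q_\phi}\bigr)+O(1),\qquad\|T^n(1-\Pi_+)\|=O(n^{2\kappa+1}).
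\]
\end{lemma}

\begin{proof}
Let $W$ be the radical of the form on $Q_\phi$. The filtration $W\subset W^\perp\subset\hD$ is invariant. The quotient $W^\perp/W$ is a Pontryagin space with $\kappa-\dim W$ positive squares, and $Q_\phi/W$ is an invariant positive subspace of that dimension. Reversing the sign on its orthogonal complement gives an equivalent Hilbert norm, for which $T$ is unitary. The quotient $\hD/W^\perp$ is dual to $W$, so the eigenvalues on it have modulus at most one.

Hence the spectrum outside the closed disc is that of $T|_W$, with the same multiplicities. This gives all the claims but the last. The block triangular form also gives $\|(z-T)^{-1}\|\le C(|z|-1)^{-2\kappa-1}$ for $|z|>1$ close to $1$. Integrate $z^n(z-T)^{-1}$ over $|z|=1+1/n$.
\end{proof}

\subsection{Comparison with the prequantum operator}

Fix $J$. Let $G\colon\Omega^0\to\Omega^{0,1}$ be the generalized inverse of the elliptic operator $-b=\nabla''^*$, and put $E=pG$. By Proposition \ref{decomp} and its proof, the bounded maps $E\colon L^2\to\hD$ and $F\colon\hD\to L^2$ satisfy
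\begin{equation}\label{EF}
FE=1-S_0,\qquad EF=1-S_1 .
\end{equation}
Here $S_0$ is the $L^2$ projection onto holomorphic sections, and $S_1$ is the $L^2$ projection onto $Q_J\oplus\ker\nabla''^*\subset D^1$. Both are smoothing and of finite rank. Put
\[
K=FT-UF\colon\hD\to L^2,\qquad K'=TE-EU\colon L^2\to\hD .
\]

\begin{lemma}\label{bounded}
We have $KE=UA$, where $A\in\Psi^{-2}$ has a bounded kernel. The operators $K$ and $K'$ are Hilbert--Schmidt.
\end{lemma}

\begin{proof}
The operator $F'=U^{-1}FT$ is the operator \eqref{F} for another compatible complex structure $J'$. Since $F\nabla=F'\nabla=1$, we have $(F'-F)p=F'-F$. Hence $A=(F'-F)G$, which is classical of order $-2$.

Let $v$ and $v'$ span the $(1,0)$ tangent lines of $J$ and $J'$ at a point. At a covector $\xi$, the symbol of $F$ is $y\mapsto y(v)/(i\xi(v))$, and the symbol of $G$ is a covector $y$ with $\xi\wedge y=\omega$. So the principal symbol of $A$ is
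\[
\frac{y(v')}{i\xi(v')}-\frac{y(v)}{i\xi(v)}=\frac{\omega(v,v')}{i\,\xi(v)\,\xi(v')} .
\]
As $J$ and $J'$ induce the same orientation, we may take $v'=v+\mu\bar v$ with $|\mu|<1$. On the circle where $w=\xi(v)$ has modulus one, the symbol is a multiple of $(w^2+\mu)^{-1}=w^{-2}-\mu w^{-4}+\cdots$, which has mean zero.

The kernel of a classical operator of order $-2$ on a surface is a bounded function plus a multiple of $\log\operatorname{dist}(x,y)$. The coefficient of the logarithm is proportional to this mean. So the kernel of $A$ is bounded, and in particular $KE$ is Hilbert--Schmidt. By \eqref{EF}, the operators $K$ and $K'$ differ from $(KE)F$ and $E(KE)$ by operators of finite rank.
\end{proof}

\begin{theorem}\label{trace}
Every quantomorphism $\phi$ of a surface has a $T$-invariant quantization $Q_\phi\subset\hD$ such that
\[
N_n=-\tr\bigl(T^n|_{Q_\phi}\bigr)+O(n^{2\kappa+3})
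\]
over all $n\geq 1$ for which $\phi^n$ has nondegenerate fixed points. If this holds for every $n$, then $\exp\sum_{n\ge1}N_nz^n/n$ extends holomorphically to the unit disc, where it has at most $\kappa$ zeros.
\end{theorem}

\begin{proof}
By the local formula of Atiyah--Bott \cite{AB}, $N_n$ is the alternating sum of the flat traces of pullback by $\phi^n$ on forms of degree $0$, $1$ and $2$. Multiplication by $\omega$ identifies the first and the last, so $N_n=2\ftr U^n-\ftr T^n$. On one-forms, $1=\nabla b+EFp+S_1p$. Hence, by (F1),
\begin{equation}\label{N}
-N_n=\ftr(FT^nE)-\ftr U^n+\tr_{\hD}(T^nS_1).
\end{equation}
Telescoping twice gives
\begin{equation}\label{tele}
FT^nE=U^nFE+\sum_{j+k=n-1}U^jKEU^k+\sum_{j+k+l=n-2}U^jKT^kK'U^l .
\end{equation}

The first term has flat trace $\ftr U^n+O(1)$. Since $\phi$ preserves area, the kernel of each $U^jKEU^k$ has the same supremum as that of $A$. So the first sum contributes $O(n)$, by (F3). The terms of the second sum are of trace class by Lemma \ref{bounded}. Using (F2), and then Lemma \ref{growth} to discard $1-\Pi_+$, we obtain from \eqref{N}
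\[
-N_n=\tr(T^n\Pi_+S_1)+\sum_{j+k+l=n-2}\tr(U^jKT^k\Pi_+K'U^l)+O(n^{2\kappa+3}).
\]

Identity \eqref{tele} also holds with $E$ and $K'$ replaced by the finite rank operators $\Pi_+E$ and $\Pi_+K'$. Taking its trace shows that the last sum is
\[
\tr(FT^n\Pi_+E)+O(n)=\tr\bigl(T^n\Pi_+(1-S_1)\bigr)+O(n).
\]
Thus $-N_n=\tr(T^n\Pi_+)+O(n^{2\kappa+3})$, and Lemma \ref{growth} gives the formula.

Finally, $\exp\sum N_nz^n/n$ is the polynomial $\det(1-zT|_{Q_\phi})$ times the exponential of a power series with polynomially bounded coefficients.
\end{proof}

\begin{remark}
The bound $\kappa$ is attained. For a linear map of the torus with eigenvalues $\lambda>1$ and $\lambda^{-1}$, Faure's computation of the resonances \cite{F} gives $N_n=-(\lambda^{n/2}-\lambda^{-n/2})\tr\widehat U^n$, where $\widehat U$ is a unitary matrix of size $\kappa$.
\end{remark}

\section{The zeta function of a Reeb flow}\label{flows}

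Let $(Y,\alpha)$ be a closed contact three-manifold with nondegenerate Reeb flow $\varphi_t$, generated by $R$. On complex differential forms, write $X$ for the Lie derivative along $R$, $\iota$ for contraction with $R$, and $\alpha$ and $L$ for wedge product with $\alpha$ and $d\alpha$. Choose a metric with $|\alpha|=1$ and $*\alpha=d\alpha$. The flow preserves its volume form. Put
\[
\cN=\sum_\gamma\epsilon(\gamma)\frac{T_\gamma}{m(\gamma)}\,\delta_{T_\gamma},
\]
a distribution on $\R$ whose Laplace transform is formally $-\zeta'/\zeta$.

The role of the prequantum connection is now played by $d+s\alpha$. We will correct it to a differential, by a term that involves the flow only through its unitary action on functions.

\subsection{A differential}

Let $\cA$ be the space of operator valued distributions in $t$ of the form
\[
\sum_{j=0}^NA_j\,\delta_0^{(j)}(t)+\mathbf 1_{t\ge0}\,A(t)e^{-tX},
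\]
where the $A_j$ are pseudodifferential operators on forms, and $A(t)$ is a smooth family of them of some fixed order. Since pseudodifferential operators are preserved by conjugation with $e^{-tX}$, $\cA$ is an algebra under convolution. It contains the central element $s=\delta_0'$ and the element $r=\mathbf 1_{t\ge0}e^{-tX}$, which is inverse to $s+X$.

For $a\in\cA$, define a distribution $\tau(a)$ on $(0,\infty)$ by the flat supertrace
\[
\langle\tau(a),\chi\rangle=\str^\flat\int\chi(t)A(t)e^{-tX}dt .
\]
Then $\tau(sa)=\partial_t\tau(a)$. Also $\tau$ vanishes on supercommutators. This follows from (F1), after writing a convolution $\int_0^ta(u)a'(t-u)\,du$ as $\int_0^1t\,a(\theta t)a'((1-\theta)t)\,d\theta$.

Put $\nabla_s=d+s\alpha$ and $k=r\iota$.\footnote{The contraction $k$ is familiar from work on the torsion of Anosov flows; see \cite{CD}.} The element $r$ commutes with $d$, $\alpha$, $\iota$ and $L$, and $L$ commutes with $\nabla_s$ and $k$. Cartan's formula gives
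\[
\{\nabla_s,k\}=1,\qquad k^2=0,\qquad\nabla_s^2=sL .
\]
Define
\[
V=s(\alpha-Lr\iota),\qquad\dot V=\alpha-Lr\iota+sLr^2\iota,\qquad d_V=d+V,\qquad Z=\alpha k .
\]

\begin{lemma}\label{alg}
We have $d_V^2=0$, $\{d_V,k\}=1$, $[Z,d_V]=\dot V$ and $\tau(Z)=-\cN$.
\end{lemma}

\begin{proof}
Since $d_V=\nabla_s-sLk=\nabla_sk\nabla_s$, the first two identities follow from those above. Next,
\[
[\nabla_s,\alpha k]=Lk-\alpha,\qquad[k,\alpha k]=rk,
\]
which give the third. The operator $\alpha\iota$ projects onto the forms $\alpha\wedge\eta$ with $\iota\eta=0$. By Guillemin's trace formula \cite{G,DZ}, the flat trace of $e^{-tX}$ on $j$-forms annihilated by $\iota$ is
\[
\sum_\gamma\frac{T_\gamma}{m(\gamma)}\,\frac{\tr\Lambda^jP_\gamma}{|\det(1-P_\gamma)|}\,\delta_{T_\gamma}.
\]
Summing with the signs $(-1)^{j+1}$ gives $-\cN$.
\end{proof}

The dimension enters through the following observation. The operator $L\iota=\iota L$ vanishes except on one-forms. So in $V$ and $\dot V$ we may replace $r$ by its restriction $r_0$ to functions, extended by zero to other degrees.

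Fix $c\ge1$ such that $\|e^{-tX}\|\le Ce^{(c-1)t}$ on $L^2$ forms for $t\geq 0$. The Laplace transform turns $s$ into a complex number and $r$ into the resolvent. We keep the same letters for the transforms. Then $k$ and $Z$ are bounded on $L^2$ for $\Re s\ge c$. But $V$ is bounded and holomorphic for all $\Re s>0$, with derivative $\dot V$, because $\|r_0\|\le1/\Re s$.

\subsection{The terms that are not of trace class}

Fix $\Lambda>0$. Let $\Pi$ be the spectral projection of the Hodge Laplacian $\Delta$ onto $[0,\Lambda]$, and let $h=d^*\Delta^{-1}(1-\Pi)$. Then
\[
\{d,h\}=1-\Pi,\qquad h^2=h\Pi=\Pi h=0,\qquad\|h\|\le\Lambda^{-1/2}.
\]
As $h\in\Psi^{-1}$, a product of bounded operators containing four factors $h$ is of trace class. Define operators on functions by
\[
K_j=\iota\,h(\alpha h)^jL,\qquad j\ge0 .
\]
The kernel of $K_0$ is the Gauss linking integrand of the flow. The next lemma is a form of the estimate that underlies Arnold's asymptotic linking number \cite{Ar,V}.

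\begin{lemma}\label{gauss}
We have $K_j\in\Psi^{-2-j}$, and $\sup_{x,y}\int_0^1|K_j(x,\varphi_ty)|\,dt<\infty$.
\end{lemma}

\begin{proof}
The principal symbol of $h$ is a multiple of the contraction $\iota_\xi$. So the symbol of $K_j$ of order $-1-j$ is a multiple of $\iota\,\iota_\xi\,d\alpha=-\iota_\xi\,\iota\,d\alpha=0$. This proves the first claim.

For the second it suffices to consider a short orbit segment $y(t)$ in a small normal coordinate ball centred at $x$. Let $t=0$ be the point of the segment nearest to $x$, and let $a=|y(0)|$. The distance $\rho=|y(t)|$ satisfies $\rho\ge a$ and $2\rho\ge|y(t)-y(0)|$, so $\rho^2\ge C^{-1}(a^2+t^2)$. For $j\ge1$ we have $|K_j|\le C(1+|\log\rho|)$, and the integral is bounded.

For $j=0$, we have $K_0f=\iota*d\,\Delta^{-1}(1-\Pi)(f\alpha)$. By the Hadamard expansion, which follows from that of the heat kernel \cite[Chapter 2]{BGV}, the kernel of $\Delta^{-1}(1-\Pi)$ is $\mathcal P/4\pi\rho$ plus a term with bounded first derivatives. Here $\mathcal P$ is parallel transport along the geodesic from $y$ to $x$, and its covariant derivative is $O(\rho)$. Hence
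\[
K_0(x,y)=\pm\frac{\det\bigl(R(x),\operatorname{grad}_x\rho,\mathcal PR(y)\bigr)}{4\pi\rho^2}+O(1).
\]

In the determinant we may replace $R(x)$ by $R(x)-\mathcal PR(y)=O(\rho)$. The cross product of the other two vectors has length equal to the sine of the angle between $R(y)$ and the radial direction at $y$. This is at most $C|y\times\dot y|/\rho$. Since $y(t)=y(0)+t\dot y(t)+O(t^2)$, we have $|y\times\dot y|\le C(a+t^2)$. Therefore
\[
|K_0(x,y(t))|\le C\,\frac{a+t^2}{a^2+t^2}+C,
\]
whose integral is bounded independently of $a$.
\end{proof}

Put $S=1-\{d_V,h\}=\Pi-Vh-hV$. It commutes with $d_V$, and $hS^j=h(-Vh)^j$. So
\begin{equation}\label{H}
H=\sum_{j=0}^3h(-Vh)^j\qquad\text{satisfies}\qquad\{d_V,H\}=1-S^4 .
\end{equation}

\begin{proposition}\label{laplace}
The distribution $e^{-ct}\cN$ is tempered. For $\Re s>c$, the Laplace transform of $-\cN$ is the sum of $\str(ZS^4)$ and a function holomorphic in $\Re s>0$.
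\end{proposition}

\begin{proof}
By Lemma \ref{alg} and \eqref{H}, on $(0,\infty)$ we have
\[
-\cN=\tau(ZS^4)+\tau(Z\{d_V,H\})=\tau(ZS^4)+\tau(\dot VH).
\]
Multiply by a smooth function $\psi(t)$ that vanishes near $(-\infty,0]$ and equals $1$ on a half line containing all the periods. This does not change $\cN$.

The transform of $ZS^4$ is holomorphic and of polynomial growth in trace norm for $\Re s\ge c$. So $\str(ZS^4)$ is the transform of a distribution $u$ supported in $[0,\infty)$, with $e^{-ct}u$ tempered. By Laplace inversion and (F2), $u=\tau(ZS^4)$ on $(0,\infty)$. The difference $u-\psi u$ has compact support, so its transform is entire.

The element $\dot VH$ is a finite sum of monomials $\pm s^aC_1hC_2h\cdots C_lh$, where each $C_i$ is $\alpha$, $Lr_0\iota$ or $Lr_0^2\iota$. If every $C_i$ is $\alpha$, the monomial is supported at $t=0$ and $\tau$ vanishes on it. Otherwise a cyclic permutation brings it to the form
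\[
\pm s^aK_{j_1}r_0^{e_1}\cdots K_{j_n}r_0^{e_n},\qquad e_i\in\{1,2\}.
\]

Each $K_j$ is Hilbert--Schmidt, having order less than $-3/2$. So if $n\ge2$, the transform of this monomial is of trace class and holomorphic for $\Re s>0$, with polynomial growth for $\Re s\ge c$. The argument given for $ZS^4$ shows that its contribution is holomorphic in $\Re s>0$.

If $n=1$, the contribution is $\pm\partial_t^a\bigl(t^{e_1-1}\tau(K_jr_0)\bigr)$. The operator $\int\chi(t)K_je^{-tX}dt$ has kernel $\int\chi(t)K_j(x,\varphi_ty)\,dt$. By Lemma \ref{gauss} and (F3),
\[
|\langle\tau(K_jr_0),\chi\rangle|\le C\sum_{l\ge0}\ \sup_{[l,l+1]}|\chi| .
\]
So this contribution, multiplied by $\psi$, is tempered, and its transform is holomorphic in $\Re s>0$.
\end{proof}

\subsection{Reduction to finite dimensions}

From now on $s$ is a complex number. Let $\cH$ be the space of $L^2$ forms $w$ with $dw\in L^2$, in which smooth forms are dense.

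The identity $dV=-Vd-V^2$ holds on smooth forms, in the sense of distributions, for large $\Re s$. By analytic continuation it holds for $\Re s>0$. Hence $V$ preserves $\cH$, and $(\cH,d_V)$ is a complex for all $\Re s>0$. In the same way, for $\Re s>c$ the operators $k$ and $Z$ preserve $\cH$, and the operator identities of Lemma \ref{alg} hold on $\cH$. In particular the complex is then acyclic.

\begin{lemma}\label{coh}
Let $\Re s>0$. The complex $(\cH,d_V)$ has no cohomology in degrees $0$ and $3$. Its cohomology in degree $1$ is isomorphic to the space of one-forms $u\in L^2_{-1}$ with $\nabla_su=0$.
\end{lemma}

\begin{proof}
In degrees $0$ and $2$ we have $d_V=\nabla_s$. Since $\nabla_{\pm s}^2=\pm sL$, both $\nabla_s$ and $\nabla_{-s}$ are injective on functions. This settles degree $0$. On two-forms $\nabla_s$ has surjective symbol, and so closed range. The annihilator of the range is the kernel of $\nabla_{-s}$ on functions, which settles degree $3$.

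For a one-form $w\in L^2$ put $u=w-\nabla_s(r_0\iota w)\in L^2_{-1}$. Then $\nabla_su=d_Vw$. Since $\iota\nabla_sf=(X+s)f$ for functions, $u=0$ exactly when $w$ is exact. So $w\mapsto u$ is injective on cohomology.

Conversely, let $u\in L^2_{-1}$ satisfy $\nabla_su=0$. Then $du\in L^2_{-1}$, so the decomposition $u=dhu+h\,du+\Pi u$ gives $u=w+\nabla_sf$ with $w$ and $f$ in $L^2$. Also $sLu=\nabla_s^2u=0$, which means that $\iota u=0$. Thus $(X+s)f=-\iota w$, and $f=-r_0\iota w$.
\end{proof}

\begin{theorem}\label{reeb}
Let $\alpha$ be a nondegenerate contact form on a closed three-manifold. The series \eqref{zeta}, summed as in the Introduction, converges for large $\Re s$, and $\zeta$ extends holomorphically to $\Re s>0$. It vanishes at such a point $s$ if and only if
\[
du+s\,\alpha\wedge u=0
\]
for some nonzero one-form $u$ of class $L^2_{-1}$.
\end{theorem}

\begin{proof}
By Proposition \ref{laplace}, for $\Re s>c$ the sum in \eqref{zeta} converges to $\langle\cN,t^{-1}e^{-st}\rangle$, and $\zeta'/\zeta$ is the transform of $-\cN$. Let $\cU$ be an open disc with closure in $\Re s>0$ that meets $\Re s>c$. Such discs exhaust the half plane, so it suffices to prove the theorem on $\cU$. Choose $\Lambda$ so large that $\|V\|\,\|h\|\le1/2$ on $\cU$.

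\emph{Step 1: a finite dimensional model.} We use the formulas of the homological perturbation lemma \cite{Cr}. Let $C^*$ be the range of $\Pi$, and put
\[
\hat h=h(1+Vh)^{-1}=(1+hV)^{-1}h,\qquad\mu=(1+hV)^{-1}|_{C^*},\qquad\nu=\Pi(1+Vh)^{-1}.
\]
These are holomorphic on $\cU$, and $\hat h$ and $\mu$ take values in $\cH$. On $\cH$ we compute
\[
(1+hV)\bigl(1-\{d_V,\hat h\}\bigr)(1+Vh)=\Pi-h(dV+Vd+V^2)h=\Pi ,
\]
so $1-\{d_V,\hat h\}=\mu\nu$. From $h^2=h\Pi=\Pi h=0$ we get $\nu\mu=1$ and $\nu h=0$. Hence $\partial=\nu d_V\mu$ is a holomorphic family of differentials on $C^*$, and $\mu$ and $\nu$ are inverse homotopy equivalences between $(C^*,\partial)$ and $(\cH,d_V)$.

The derivative $\dot\mu$ takes values in the range of $h$. So $\nu\dot\mu=0$, and therefore $\dot\nu\mu=0$. It follows that $\dot\partial=\nu\dot V\mu$.

\emph{Step 2: the trace.} Let $s\in\cU$ with $\Re s>c$, and put $W=\hat h-H=(hV)^4(1+hV)^{-1}h$. Since $dh$ and $hd$ are bounded, $W$, $dW$ and $Wd$ are of trace class. As $[d,Z]$ is bounded, so is $\{d,ZW\}$. Its supertrace is zero, as one sees by truncating with the spectral projections of $\Delta$, which commute with $d$. Also $\str\{V,ZW\}=0$.

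Thus $\str\{d_V,ZW\}=0$. Since $\{d_V,W\}=S^4-\mu\nu$ and $[Z,d_V]=\dot V$, this says that
\[
\str(ZS^4)=\str(\dot VW)+\str(\nu Z\mu).
\]
The first term on the right is holomorphic on all of $\cU$. For the second, note that $\dot\partial=[\nu Z\mu,\partial]$ by Step 1. So for any operator $\ell$ of degree $-1$ on $C^*$ with $\{\partial,\ell\}=1$,
\[
\str(\nu Z\mu)=\str(\dot\partial\,\ell)=:\Theta(s).
\]
By Proposition \ref{laplace}, $\zeta'/\zeta-\Theta$ extends holomorphically to $\cU$.

\emph{Step 3: the poles.} The function $\Theta$ is defined wherever $(C^*,\partial)$ is acyclic. It does not depend on $\ell$, because $\ell_1-\ell_2=[\partial,\ell_2\ell_1]$ and $\{\partial,\dot\partial\}=0$. The complex is acyclic for $\Re s>c$, and hence outside a discrete subset of $\cU$. A holomorphic change of frame $g(s)$ alters $\Theta$ by the holomorphic function $\str(\dot gg^{-1})$.

By Lemma \ref{coh}, $\partial$ is everywhere injective on $C^0$ and surjective onto $C^3$. So near any point of $\cU$ there are holomorphic frames in which the complex is the direct sum of two identity maps and a square matrix $\mathcal M(s)$ from degree $1$ to degree $2$. In these frames
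\[
\Theta=\tr(\dot{\mathcal M}\mathcal M^{-1})=(\det\mathcal M)'/\det\mathcal M .
\]

Hence $\zeta'/\zeta$ is meromorphic on $\cU$, with simple poles whose residues are positive integers. The poles lie exactly where the complex has cohomology in degree $1$. So $\zeta$ is holomorphic on $\cU$, and Lemma \ref{coh} identifies its zeros.
\end{proof}

\subsection{Further questions}

In Theorem \ref{trace} the number of zeros is bounded by the dimension of the quantization. We have not proved a corresponding bound for flows.

\begin{question}
Fix $\varepsilon>0$. Is the number of zeros of $\zeta$ with $\Re s\ge\varepsilon$ and $|\Im s|\le T$ at most $\frac{T^2}{4\pi^2}\int_Y\alpha\wedge d\alpha+o(T^2)$?
\end{question}

For Anosov flows, the behaviour of $\zeta$ at $s=0$ is the subject of Fried's conjecture. Theorem \ref{reeb} places this point on the boundary of the domain of $\zeta$ for every nondegenerate Reeb flow.

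\begin{question}
To what extent is the behaviour of $\zeta(s)$ as $s\to0^+$ determined by the topology of $Y$ and the contact volume?
\end{question}

\end{document}
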